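\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\lambda}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Ancient solutions of viscous Hamilton--Jacobi equations]{Classification of ancient solutions of viscous Hamilton--Jacobi equations and conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the ancient solutions with bounded gradient of $w_t=\Delta w+H(\nabla w)$ on $\R^n$, for every $n$ and every smooth $H$ with positive definite Hessian. Modulo constants, they correspond bijectively to the compactly supported probability measures on $\R^n$. All of them are limits of solutions glued from finitely many plane waves. For $n=1$ this extends the description of the bounded entire solutions of Burgers' equation to every flux with $f''>0$.
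\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $H:\R^n\to\R$, $n\ge1$, be a smooth function with $D^2H>0$. The \emph{viscous Hamilton--Jacobi equation}
\begin{equation}\label{eq-HJ}
w_t=\Delta w+H(\nabla w)
\end{equation}
governs the value function of a controlled Brownian motion, and is a basic model for a growing interface. When $n=1$, the function $u=-w_x$ solves the \emph{viscous conservation law}
\begin{equation}\label{eq-CL}
u_t+f(u)_x=u_{xx},\qquad f(u):=H(-u).
\end{equation}
Every solution of \eqref{eq-CL} arises in this way from a solution $w$, which is unique up to a constant.

\begin{defn}[Ancient and entire solutions]
A classical solution $w$ of \eqref{eq-HJ} on $\R^n\times(-\infty,T)$ is called ancient if $\nabla w$ is bounded, and entire if in addition $T=+\infty$. For a compact convex set $K\subset\R^n$, we denote by $\cE_K$ the set of entire solutions with $\nabla w\in K$ and $w(0,0)=0$, with the topology of locally uniform convergence.
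\end{defn}

Every ancient solution extends uniquely to an entire one. These solutions describe the long-time behavior of \eqref{eq-HJ}. Indeed, let $w$ have Lipschitz initial data with gradient in $K$, and let $t_j\to+\infty$. Then for any points $x_j$ a subsequence of $w(\cdot+x_j,\cdot+t_j)-w(x_j,t_j)$ converges to an element of $\cE_K$.

\smallskip
The simplest entire solutions are the \emph{plane waves}
\[
\ell_q(x,t):=q\cdot x+H(q)\,t,\qquad q\in\R^n .
\]
They correspond to the constant solutions of \eqref{eq-CL}. The next ones are the \emph{viscous shocks}, which are traveling waves joining two plane waves.

\smallskip
\emph{Cole--Hopf solutions:} When $H(p)=a|p|^2$, the function $e^{aw}$ solves the heat equation. By Widder's theorem on positive ancient solutions of that equation (see \cite{W}, and \cite{LZ} for all dimensions), the entire solutions with $w(0,0)=0$ are exactly
\begin{equation}\label{eq-CH}
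w=\frac1a\log\int e^{a\ell_q}\,d\nu(q),
\end{equation}
where $\nu$ is a compactly supported probability measure.

\smallskip
Gallay and Scheel \cite{GS} used this parametrization to study the $\omega$-limit sets of Burgers' equation. They also proved that, for a general convex flux, every $\omega$-limit set contains a constant or a shock. Their description of the entire solutions depends on the Cole--Hopf transformation, and the case of other fluxes was left open. For non-quadratic Hamiltonians on $\R^n$, the results known to us are Liouville theorems for solutions of sublinear growth; see Souplet and Zhang \cite{SZ} and Chabi and Souplet \cite{CS} for $H(p)=|p|^m$. Without viscosity there is a max-plus representation theory \cite{AGW}.

One is led to ask whether Widder's theorem survives when the equation cannot be linearized. We will show that it does, in every dimension.

\medskip
The \emph{building blocks} of our construction are finitely many plane waves with distinct slopes $q_1,\dots,q_k\in K$ and phases $c\in\R^k$. Fix $0<\la\le\Lambda$ with $\la I\le D^2H\le\Lambda I$ on $K$, and set
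\begin{equation}\label{eq-bar}
w_c^-:=\max_i\,(\ell_{q_i}+c_i),\qquad
w_c^+:=\frac2\la\log\sum_{i=1}^k e^{\frac\la2(\ell_{q_i}+c_i)} .
\end{equation}
We will see that $w_c^+$ is a \emph{supersolution}, and that exactly one entire solution lies between $w_c^-$ and $w_c^+$.

The phases are not good coordinates when $k\to\infty$, because the gap between the two barriers may grow like $\log k$. We use the dual variables instead. Given an entire solution $w$, let $m(\cdot,s)$, $s>0$, be the probability density which solves the adjoint linearized equation
\begin{equation}\label{eq-FP}
m_s=\Delta m-\operatorname{div}\big(m\,\nabla H(\nabla w(\cdot,-s))\big),\qquad m(\cdot,0)=\delta_0 .
\end{equation}
The \emph{spectral measure} $\nu[w]$ is defined by
\begin{equation}\label{eq-nu}
\int\varphi\,d\nu[w]:=\lim_{s\to+\infty}\int\varphi(\nabla w(y,-s))\,m(y,s)\,dy,\qquad\varphi\in C(\R^n).
\end{equation}
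It records the share of each plane wave in the value $w(0,0)$. Let $\cP(K)$ be the set of probability measures on $K$, with the weak topology. We can now state the classification.

\begin{thm}\label{thm-main}
For every compact convex $K\subset\R^n$, the limit \eqref{eq-nu} exists for all $w\in\cE_K$, and $w\mapsto\nu[w]$ is a homeomorphism of $\cE_K$ onto $\cP(K)$. Thus every compactly supported probability measure $\nu$ is the spectral measure of exactly one entire solution $w^\nu$ with $w^\nu(0,0)=0$, and the ancient solutions of \eqref{eq-HJ} are precisely the functions $w^\nu+\mathrm{const}$.

If the support of $\nu$ is $\{q_1,\dots,q_k\}$, then $w_c^-\le w^\nu\le w_c^+$ for some $c\in\R^k$. These multi-wave solutions are dense in $\cE_K$.
\end{thm}

\begin{cor}\label{cor-CL}
Let $f$ be smooth with $f''>0$. The entire solutions of \eqref{eq-CL} with values in $[\alpha,\beta]$ form a space homeomorphic to $\cP([\alpha,\beta])$. Dirac masses correspond to constants, measures supported on exactly two points correspond to viscous shocks, and all other measures give solutions which are not traveling waves.
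\end{cor}

In one dimension, formula \eqref{eq-CH} itself persists up to a bounded error, if its exponent is allowed to vary with the slope.

\begin{thm}\label{thm-1d}
Let $n=1$, let $K$ be a compact interval, and set $a:=H''/2$ and $C_0:=2\log2\;|K|\operatorname{Lip}_K(1/a)$. For a finite measure $\mu\neq0$ on $K$, define $V_\mu(x,t)$ by
\begin{equation}\label{eq-V}
\int_K e^{a(q)\,(\ell_q-V_\mu)}\,d\mu(q)=1 .
\end{equation}
For every $w\in\cE_K$ there is a $\mu$ with $|w-V_\mu|\le C_0$ on $\R^2$. Conversely, every $V_\mu$ lies within $C_0$ of an entire solution with slopes in $K$.
\end{thm}

For Burgers' equation $C_0=0$, and one recovers \eqref{eq-CH}.

\begin{remark}[Similarities with the Yamabe flow and the KPP equation]
The barriers \eqref{eq-bar} follow the idea of Daskalopoulos, del Pino, King and Sesum \cite{DPKS}. Those authors observe that the explicit King solution of the Yamabe flow is, to first order, a sum of traveling waves in the pressure variable. They then trap new ancient solutions between the maximum and a corrected sum of waves. Here \eqref{eq-CH} takes the place of the King solution and $e^{aw}$ that of the pressure. The correction is made in the exponent $a$ rather than in the speeds.

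Families of entire solutions indexed by measures go back to Hamel and Nadirashvili \cite{HN} for the KPP equation. Their conjecture that finitely many fronts generate all entire solutions was recently proved by Guo, Wang and Zhou \cite{GWZ}. Logarithms of sums of exponentials were used as barriers for forced mean curvature flow in \cite{MRR}.
\end{remark}

\begin{remark}[Other ingredients and scope]
The use of \eqref{eq-FP} is the adjoint method of Evans \cite{Ev}. Lemma \ref{lem-loc} is analogous to the decay of the covariance in Eldan's stochastic localization \cite{El}. The phases are selected by a convex duality of the kind used in stochastic optimal transport \cite{MT}. The uniqueness proof starts from the monotonicity identity of Lasry and Lions \cite{LL}; the main work is to show that its boundary term at $t=-\infty$ vanishes.

Theorem \ref{thm-main} uses $H$ only near $K$. It therefore applies to $H(p)=|p|^m$, $m>1$, if $0\notin K$. We do not treat degenerate points of $H$, or solutions with unbounded gradient.
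\end{remark}

The paper is organized as follows. Section \ref{sec-CH} looks at the Cole--Hopf solutions, and section \ref{sec-super} shows that $w^+_c$ is a supersolution. In section \ref{sec-spec} we construct the spectral measure. Section \ref{sec-exist} realizes every finitely supported measure. Section \ref{sec-uniq} proves uniqueness and completes the proof of Theorem \ref{thm-main}. In section \ref{sec-geom} we describe the shape of the solutions and prove Corollary \ref{cor-CL} and Theorem \ref{thm-1d}.

\section{The Cole--Hopf solutions}\label{sec-CH}

In this section $H(p)=a|p|^2$ and $w$ is given by \eqref{eq-CH}. If $\nu=\sum_i e^{ac_i}\delta_{q_i}$, then $w$ is exactly the function $w_c^+$ of \eqref{eq-bar} with $\la=2a$. So our supersolutions are the natural extension of these explicit solutions.

Let $G$ be the heat kernel. A direct computation shows that the solution of \eqref{eq-FP} is
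\[
m(y,s)=e^{aw(y,-s)}\,G(y,s)=\int G\big(y-s\nabla H(q),s\big)\,d\nu(q).
\]
Thus $m$ is a mixture of packets of width $\sqrt s$ moving with the velocities $\nabla H(q)$. By Lemma \ref{lem-loc} below, this identifies $\nu[w]$ with Widder's measure $\nu$.

For a general $H$, even for $H(p)=p_1^2+2p_2^2$, no exponential of $w$ solves a linear equation. We will see that the splitting of $m$ into packets of width $\sqrt s$ nevertheless persists.

\section{The supersolution $w_c^+$}\label{sec-super}

From now on $K,\la,\Lambda$ are fixed, and $C$ denotes constants which depend only on $n,\la,\Lambda$. Set
\[
F(v):=v_t-\Delta v-H(\nabla v),\qquad R(p,q):=H(q)-H(p)-\nabla H(p)\cdot(q-p).
\]
Then
\begin{equation}\label{eq-R}
\tfrac\la2|p-q|^2\le R(p,q)\le\tfrac\Lambda2|p-q|^2,\qquad p,q\in K.
\end{equation}

We use the following standard facts (see \cite{LSU}; one may modify $H$ away from $K$).
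\begin{itemize}
\item The comparison principle holds for sub- and supersolutions with bounded gradient.
\item Lipschitz initial data at time $t_0$ with gradient in $K$ generate a unique solution with bounded gradient for all $t>t_0$, and this gradient stays in $K$.
\item For $t\ge t_0+1$, each space-time derivative of positive order of this solution is bounded in terms of $H$, $K$ and the order.
\end{itemize}
In particular, entire solutions have bounded derivatives of all positive orders, and $\cE_K$ is compact in $C^\infty_{loc}$.

For $a>0$ put $S_a(v_1,\dots,v_k):=a^{-1}\log\sum_i e^{av_i}$. This expression is increasing in each $v_i$ and commutes with the addition of a constant. Its derivative with respect to $1/a$ is the entropy of the weights $\theta_i:=e^{a(v_i-S_a)}$, which lies in $[0,\log k]$. Hence
\begin{equation}\label{eq-S}
0\le S_a-S_b\le\Big(\frac1a-\frac1b\Big)\log k,\qquad 0<a\le b\le\infty,\quad S_\infty:=\max .
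\end{equation}

\begin{lemma}\label{lem-super}
Let $v_1,\dots,v_k$ be smooth functions with gradients in a convex set $J$, and let $v:=S_a(v_1,\dots,v_k)$. Then $\nabla v\in J$. If all $F(v_i)\ge0$ and $D^2H\ge2aI$ on $J$, then $F(v)\ge0$. If all $F(v_i)\le0$ and $D^2H\le2aI$ on $J$, then $F(v)\le0$. In particular, $w_c^+$ is a supersolution of \eqref{eq-HJ}.
\end{lemma}

\begin{proof}
We have $\sum\theta_i=1$ and
\[
v_t=\sum\theta_i(v_i)_t,\qquad \nabla v=\sum\theta_i\nabla v_i,\qquad
\Delta v=\sum\theta_i\big(\Delta v_i+a|\nabla v_i-\nabla v|^2\big).
\]
Since $\sum\theta_i(\nabla v_i-\nabla v)=0$, it follows that
\[
F(v)=\sum\theta_i\Big(F(v_i)+R(\nabla v,\nabla v_i)-a|\nabla v_i-\nabla v|^2\Big).
\]
Taylor's formula gives the sign in both cases.
\end{proof}

\begin{lemma}\label{lem-trap}
Let $\underline w\le\overline w$ on $\R^{n+1}$. Assume that $\overline w$ is a smooth supersolution and $\underline w$ is the maximum of finitely many smooth subsolutions, all with gradients in $K$. Then there is an entire solution $w$ with $\nabla w\in K$ and $\underline w\le w\le\overline w$.
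\end{lemma}

\begin{proof}
Let $w_j$ solve \eqref{eq-HJ} for $t>-j$ with $w_j(\cdot,-j)=\underline w(\cdot,-j)$. By comparison, $\underline w\le w_j\le\overline w$. The derivative bounds give a subsequence which converges in $C^\infty_{loc}$.
\end{proof}

\section{The spectral measure}\label{sec-spec}

Let $w$ be an entire solution with $\nabla w\in K$, and let
\[
L_w:=\partial_t-\Delta-\nabla H(\nabla w)\cdot\nabla .
\]
If $\partial$ is the derivative in a constant direction of space-time, then
\begin{equation}\label{eq-lin}
L_w(\partial w)=0,\qquad L_w(\partial^2w)=D^2H(\nabla w)[\nabla\partial w,\nabla\partial w]\ge\la|\nabla\partial w|^2 .
\end{equation}
If $\tilde w$ is another solution, then
\begin{equation}\label{eq-diff}
L_w(w-\tilde w)=-R(\nabla w,\nabla\tilde w)\le0 .
\end{equation}
We begin with a space-time form of Oleinik's inequality.

\begin{lemma}\label{lem-convex}
The function $w$ is convex on $\R^{n+1}$.
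\end{lemma}

\begin{proof}
Let $\partial$ be the derivative along $\zeta=(\xi,\tau)$. We may assume $\tau\le0$. Suppose that the bounded function $\partial^2w$ has infimum $-\delta<0$. After translating and passing to a limit, we may assume that the infimum is attained at the origin. By \eqref{eq-lin} and the strong maximum principle, $\partial^2w\equiv-\delta$ for $t\le0$. Then $\partial w$ is unbounded on the ray $\{r\zeta:r\ge0\}$, a contradiction.
\end{proof}

Let $B_s$ be a standard Brownian motion in $\R^n$. The \emph{backward characteristic} of $w$ from $(x,t)$ is the solution of
\[
dX_s=\nabla H(\nabla w(X_s,t-s))\,ds+\sqrt2\,dB_s,\qquad X_0=x .
\]
The drift is bounded and Lipschitz. By Girsanov's theorem \cite{KS}, the law of $X_s$ is equivalent to Lebesgue measure for $s>0$. When $(x,t)=(0,0)$, its density is $m(\cdot,s)$. If $\phi$ is smooth and $\nabla\phi$, $L_w\phi$ are bounded, It\^o's formula gives
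\begin{equation}\label{eq-ito}
\phi(X_s,t-s)=\phi(x,t)-\int_0^sL_w\phi\,d\sigma+\sqrt2\int_0^s\nabla\phi\cdot dB_\sigma ,
\end{equation}
where the integrands are evaluated at $(X_\sigma,t-\sigma)$.

By \eqref{eq-lin}, $P_s:=\nabla w(X_s,t-s)$ is a bounded martingale. It therefore converges almost surely to a random vector $Q\in K$. We denote the law of $Q$ by $\nu_{x,t}[w]$. In particular, the limit \eqref{eq-nu} exists and $\nu[w]=\nu_{0,0}[w]$. We write $\|\cdot\|$ for the norm in $L^2(\PP)$.

\begin{lemma}\label{lem-loc}
For all $s>0$,
\begin{equation}\label{eq-loc}
\E\,\Delta w(X_s,t-s)\le\frac Cs,\qquad \|P_s-Q\|\le\frac C{\sqrt s},\qquad \|X_s-x-s\nabla H(Q)\|\le C\sqrt s .
\end{equation}
Moreover, almost surely as $s\to\infty$,
\begin{equation}\label{eq-as}
X_s/s\to\nabla H(Q),\qquad(\nabla w,w_t)(X_s,t-s)\to(Q,H(Q)).
\end{equation}
\end{lemma}

\begin{proof}
Let $y(s):=\E\,\Delta w(X_s,t-s)$, which is nonnegative by Lemma \ref{lem-convex}. By \eqref{eq-lin} and \eqref{eq-ito},
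\[
y'\le-\la\,\E|D^2w|^2\le-\frac\la n\,y^2 .
\]
Hence $y(s)\le n/(\la s)$. Since $dP=\sqrt2\,D^2w\,dB$, the first of these inequalities also gives
\[
\|P_s-Q\|^2=2\int_s^\infty\E|D^2w|^2\,d\sigma\le\frac2\la\,y(s).
\]
The third bound in \eqref{eq-loc} and the first limit in \eqref{eq-as} now follow from
\[
X_s-x-s\nabla H(Q)=\int_0^s\big(\nabla H(P_\sigma)-\nabla H(Q)\big)\,d\sigma+\sqrt2\,B_s .
\]
Finally, $w_t(X_s,t-s)$ is a bounded martingale. It equals $\Delta w+H(P_s)$, which tends to $H(Q)$ in $L^1(\PP)$.
\end{proof}

\begin{lemma}\label{lem-cont}
The map $w\mapsto\nu[w]$ is continuous from $\cE_K$ to $\cP(K)$.
\end{lemma}

\begin{proof}
Let $w^j\to w$ in $\cE_K$, and drive all the characteristics from $(0,0)$ by the same Brownian motion. For fixed $s$, Gronwall's inequality gives $X_s^j\to X_s$ almost surely. Hence $\|P_s^j-P_s\|\to0$. By \eqref{eq-loc}, $\limsup_j\|Q^j-Q\|\le2C/\sqrt s$, and $s$ is arbitrary.
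\end{proof}

\section{The existence of multi-wave ancient solutions}\label{sec-exist}

In this section $q_1,\dots,q_k\in K$ are fixed distinct points.

\begin{prop}\label{prop-wc}
For each $c\in\R^k$ there is exactly one entire solution $w_c$ with gradient in $K$ and $w_c^-\le w_c\le w_c^+$. The measures $\nu_{x,t}[w_c]$ are carried by $\{q_1,\dots,q_k\}$, and
\begin{equation}\label{eq-sub}
w_c(x,t)-w_{c'}(x,t)\le\sum_i\nu_{x,t}[w_c](\{q_i\})\,(c_i-c_i'),\qquad c,c'\in\R^k.
\end{equation}
\end{prop}

\begin{proof}
Existence follows from Lemmas \ref{lem-super} and \ref{lem-trap}. Let $w$ and $\tilde w$ be any entire solutions with gradient in $K$ which lie between $w_c^\pm$ and between $w_{c'}^\pm$, respectively. Let $X$ be the characteristic of $w$ from $(x,t)$.

The function $w$ is convex, and $w-w_c^-$ is bounded by \eqref{eq-S}. So $(\nabla w,w_t)$ takes values in the convex hull of the points $(q_i,H(q_i))$. By \eqref{eq-as}, the point $(Q,H(Q))$ lies in this hull too. Since $H$ is strictly convex, $Q\in\{q_1,\dots,q_k\}$ almost surely.

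On the event $\{Q=q_i\}$, \eqref{eq-as} gives for $j\ne i$
\[
\frac1s\,(\ell_{q_i}-\ell_{q_j})(X_s,t-s)\to R(q_i,q_j)>0 .
\]
Thus, along $X$, both $w_c^\pm-\ell_{q_i}$ tend to $c_i$ and both $w_{c'}^\pm-\ell_{q_i}$ tend to $c_i'$. Hence $(w-\tilde w)(X_s,t-s)\to c_i-c_i'$.

The function $w-\tilde w$ is bounded. By \eqref{eq-diff} and \eqref{eq-ito}, it is a submartingale along $X$. This proves \eqref{eq-sub} with $w,\tilde w$ in place of $w_c,w_{c'}$. Taking $c'=c$ and exchanging the two solutions gives uniqueness.
\end{proof}

By uniqueness, adding the same constant to all the $c_i$ adds that constant to $w_c$.

\begin{prop}\label{prop-atomic}
Let $m_i>0$ and $\sum m_i=1$. There is $c\in\R^k$ with $w_c(0,0)=0$ and $\nu[w_c]=\sum m_i\delta_{q_i}$.
\end{prop}

\begin{proof}
Set $\Phi(c):=w_c(0,0)$ and $M_i(c):=\nu[w_c](\{q_i\})$. By \eqref{eq-sub}, $|w_c-w_{c'}|\le\max_i|c_i-c'_i|$. So $M$ is continuous by Lemma \ref{lem-cont}. Again by \eqref{eq-sub},
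\[
M(c')\cdot(c-c')\le\Phi(c)-\Phi(c')\le M(c)\cdot(c-c').
\]
Therefore $\Phi$ is $C^1$ and $\nabla\Phi=M$.

The function $\Psi(c):=\Phi(c)-\sum m_ic_i$ does not change when the same constant is added to all the $c_i$. The lower barrier gives
\[
\Psi(c)\ge\max_ic_i-\sum m_ic_i\ge\big(\min_im_i\big)\big(\max_ic_i-\min_ic_i\big).
\]
Hence $\Psi$ attains its minimum at some $c$, which we normalize by $\Phi(c)=0$. At this point $M_i(c)=m_i$ for all $i$.
\end{proof}

\section{Uniqueness}\label{sec-uniq}

We now show that the spectral measure determines the solution. The first step is to bound the law of a characteristic from below, in the sense of entropy, by a Gaussian. We write $\operatorname{Ent}(\gamma|\pi)=\int\log\frac{d\gamma}{d\pi}\,d\gamma$.

\begin{lemma}\label{lem-gauss}
Let $w\in\cE_K$, $x\in\R^n$, $T>0$ and $p:=\nabla w(x,-T)$. Let $\pi_x$ be the law, after time $T$, of the characteristic of $w$ from $(x,-T)$. Let $\gamma_x$ be the Gaussian measure with mean $x+T\nabla H(p)$ and covariance $2TI$. Then
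\[
\operatorname{Ent}(\gamma_x|\pi_x)\le\frac{\Lambda^2}{2\la}\,T\,\Delta w(x,-T).
\]
\end{lemma}

\begin{proof}
Let $Y_\sigma:=x+\sigma\nabla H(p)+\sqrt2B_\sigma$, so that $Y_T$ has law $\gamma_x$. The relative entropy of two path measures bounds that of their endpoints. So Girsanov's theorem and \eqref{eq-R} give
\[
\operatorname{Ent}(\gamma_x|\pi_x)\le\frac14\,\E\int_0^T|\nabla H(\nabla w)-\nabla H(p)|^2\,d\sigma
\le\frac{\Lambda^2}{2\la}\,\E\int_0^TR(p,\nabla w)\,d\sigma ,
\]
where $\nabla w$ is evaluated at $(Y_\sigma,-T-\sigma)$.

The function $v:=w-\ell_p$ satisfies $v_t-\Delta v-\nabla H(p)\cdot\nabla v=R(p,\nabla w)$. By It\^o's formula,
\[
\E\int_0^TR(p,\nabla w)\,d\sigma=v(x,-T)-\E\,v(Y_T,-2T).
\]
At $(x,-T)$ we have $\nabla v=0$ and $v_t=\Delta w$. Since $v$ is convex in space-time by Lemma \ref{lem-convex},
\[
v(y,-2T)\ge v(x,-T)-T\,\Delta w(x,-T)\qquad\text{for all }y .
\]
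The lemma follows.
\end{proof}

\begin{prop}\label{prop-uniq}
If $w,\tilde w\in\cE_K$ and $\nu[w]=\nu[\tilde w]$, then $w=\tilde w$.
\end{prop}

\begin{proof}
Let $X,\tilde X$ be the characteristics of $w,\tilde w$ from $(0,0)$. Their limiting slopes have the same law. By disintegrating the two path measures over this law, we realize $X$ and $\tilde X$ on one probability space so that $Q=\tilde Q$ almost surely. The martingale and Markov properties will be applied only to $X$ and $\tilde X$ separately. By \eqref{eq-loc},
\begin{equation}\label{eq-close}
\|P_s-\tilde P_s\|\le C/\sqrt s,\qquad\|X_s-\tilde X_s\|\le C\sqrt s .
\end{equation}
Set $z:=w-\tilde w$, $Z_s:=z(X_s,-s)$ and $\tilde Z_s:=z(\tilde X_s,-s)$.

\smallskip
\emph{Step 1: $Z_s$ and $\tilde Z_s$ converge.} By \eqref{eq-diff} and \eqref{eq-ito},
\begin{equation}\label{eq-Z}
Z_s=\int_0^sR(\nabla w,\nabla\tilde w)(X_\sigma,-\sigma)\,d\sigma+\sqrt2\int_0^s\nabla z(X_\sigma,-\sigma)\cdot dB_\sigma .
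\end{equation}
The same formula holds for $-\tilde Z_s$ with the two solutions exchanged. Hence
\begin{equation}\label{eq-A}
\E\big[Z_s-\tilde Z_s\big]=\E\int_0^s\Big(R(\nabla w,\nabla\tilde w)(X_\sigma,-\sigma)+R(\nabla\tilde w,\nabla w)(\tilde X_\sigma,-\sigma)\Big)\,d\sigma .
\end{equation}
On the other hand, $w(\cdot,-s)$ and $\tilde w(\cdot,-s)$ are convex, so
\[
Z_s-\tilde Z_s=\big[w(X_s)-w(\tilde X_s)\big]+\big[\tilde w(\tilde X_s)-\tilde w(X_s)\big]\le(P_s-\tilde P_s)\cdot(X_s-\tilde X_s).
\]
By \eqref{eq-close}, the quantity \eqref{eq-A} is therefore bounded independently of $s$.

Consequently, the first term in \eqref{eq-Z} increases to an integrable limit. The second term is a martingale which is bounded in $L^2$, by \eqref{eq-R}. So $Z_s\to Z_\infty$ almost surely and in $L^1$. In the same way $\tilde Z_s\to\tilde Z_\infty$.

\smallskip
\emph{Step 2: $Z_\infty=\tilde Z_\infty$ almost surely.} Fix $\varepsilon>0$ and $N\ge1$. For $T>0$, let $\pi_x,\gamma_x$ and $\tilde\pi_x,\tilde\gamma_x$ be the measures of Lemma \ref{lem-gauss} for $w$ and for $\tilde w$. Call a pair $(x,\tilde x)$ \emph{good} if
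\[
T\Delta w(x,-T)\le N,\qquad T\Delta\tilde w(\tilde x,-T)\le N,
\]
and the means of $\gamma_x$ and $\tilde\gamma_{\tilde x}$ are at distance at most $N\sqrt T$. By \eqref{eq-loc}, \eqref{eq-close} and Markov's inequality, $(X_T,\tilde X_T)$ is good with probability at least $1-C/N$.

We claim that there is $\eta>0$, independent of $T$, such that for every good pair and all Borel sets $U,\tilde U$ with $U\cup\tilde U=\R^n$,
\begin{equation}\label{eq-overlap}
\pi_x(U)+\tilde\pi_{\tilde x}(\tilde U)\ge\eta .
\end{equation}
Indeed, the two Gaussians have covariance $2TI$ and means at distance at most $N\sqrt T$. So the minimum of their densities has integral at least some $2\theta>0$ which depends only on $N$. Hence $\gamma_x(U)\ge\theta$ or $\tilde\gamma_{\tilde x}(\tilde U)\ge\theta$. In the first case, the entropy inequality
\[
\gamma_x(U)\,\log\frac1{\pi_x(U)}\le\operatorname{Ent}(\gamma_x|\pi_x)+\log2
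\]
and Lemma \ref{lem-gauss} give $\pi_x(U)\ge\eta:=\exp\big(-(CN+\log2)/\theta\big)$. The second case is symmetric. This proves \eqref{eq-overlap}.

Now set
\[
U(x):=\{y:\ |z(y,-2T)-z(x,-T)|>\varepsilon\}.
\]
If $|Z_T-\tilde Z_T|>2\varepsilon$, then $U(X_T)\cup U(\tilde X_T)=\R^n$. By the Markov property,
\[
\E\,\pi_{X_T}(U(X_T))=\PP(|Z_{2T}-Z_T|>\varepsilon),
\]
and the same holds for $\tilde X$. Hence \eqref{eq-overlap} yields
\[
\PP\big(|Z_T-\tilde Z_T|>2\varepsilon\big)\le\frac CN+\frac1\eta\Big(\PP\big(|Z_{2T}-Z_T|>\varepsilon\big)+\PP\big(|\tilde Z_{2T}-\tilde Z_T|>\varepsilon\big)\Big).
\]
By Step 1, the last two probabilities tend to zero as $T\to\infty$. Letting first $T\to\infty$ and then $N\to\infty$, we find that $Z_T-\tilde Z_T\to0$ in probability.

\smallskip
\emph{Step 3: conclusion.} By Steps 1 and 2, the left side of \eqref{eq-A} tends to zero as $s\to\infty$. The integrand on the right is nonnegative, so it vanishes. The law of $X_\sigma$ is equivalent to Lebesgue measure, so \eqref{eq-R} gives $\nabla z\equiv0$ for $t\le0$. The equation then gives $z_t\equiv0$, and thus $z\equiv z(0,0)=0$ for $t\le0$. Uniqueness for the Cauchy problem extends this to $t>0$.
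\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The map $w\mapsto\nu[w]$ is continuous on the compact space $\cE_K$ by Lemma \ref{lem-cont}. It is injective by Proposition \ref{prop-uniq}. Its image is closed, and by Proposition \ref{prop-atomic} it contains the finitely supported measures, which are dense in $\cP(K)$. So the map is a homeomorphism onto $\cP(K)$. The solutions with finitely supported measures are those of Proposition \ref{prop-atomic}, and they are dense in $\cE_K$.

Finally, any two normalized entire solutions belong to a common $\cE_K$, and $\nu[w]$ does not depend on $K$. This gives the statement about all ancient solutions.
\end{proof}

\section{Geometric properties of solutions}\label{sec-geom}

We first show that the support of the spectral measure determines the shape of the solution at large scales.

\begin{prop}\label{prop-shape}
Let $w=w^\nu$ and $\Sigma:=\operatorname{supp}\nu$. The measures $\nu_{x,t}[w]$ are mutually absolutely continuous, and
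\begin{equation}\label{eq-rep}
(\nabla w,w_t)(x,t)=\int(q,H(q))\,d\nu_{x,t}[w](q).
\end{equation}
Moreover,
\begin{equation}\label{eq-blow}
\lim_{\rho\to+\infty}\frac{w(\rho x,\rho t)}\rho=\max_{q\in\Sigma}\ell_q(x,t).
\end{equation}
The solution is a traveling wave $\phi(x-bt)+\kappa t$, with $b\in\R^n$ and $\kappa\in\R$, if and only if $H(q)+b\cdot q=\kappa$ on $\Sigma$.
\end{prop}

\begin{proof}
Let $t'<t$. By the Markov property, $\nu_{x,t}$ is the average of the measures $\nu_{y,t'}$ against a positive density in $y$. So $\nu_{x,t}(U)=0$ if and only if $\nu_{y,t'}(U)=0$ for almost every $y$. This proves the first assertion. In particular, all these measures have support $\Sigma$.

Formula \eqref{eq-rep} follows from \eqref{eq-as}, because $(\nabla w,w_t)$ is a bounded martingale along characteristics. By \eqref{eq-rep}, the range of $(\nabla w,w_t)$ lies in the convex hull of $\Gamma:=\{(q,H(q)):q\in\Sigma\}$. By \eqref{eq-as}, the closure of this range contains $\Gamma$.

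For a convex Lipschitz function, the limit in \eqref{eq-blow} is the support function of the range of its gradient. This proves \eqref{eq-blow}. The same two inclusions show that $w_t+b\cdot\nabla w\equiv\kappa$ exactly when $H(q)+b\cdot q=\kappa$ on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-CL}]
Take $H(p)=f(-p)$ and $K=[-\beta,-\alpha]$. For an entire solution $u$ of \eqref{eq-CL} with values in $[\alpha,\beta]$, the relations
\[
w_x=-u,\qquad w_t=f(u)-u_x,\qquad w(0,0)=0
\]
define an element of $\cE_K$. The map $w\mapsto-w_x$ is thus a continuous bijection from the compact space $\cE_K$ onto the set of such $u$. The first assertion follows from Theorem \ref{thm-main}, after the reflection $q\mapsto-q$.

Next, $u$ is a traveling wave with speed $b$ if and only if $w_t+bw_x$ is independent of $x$. By \eqref{eq-lin}, this function is then constant. A line meets the graph of $H$ in at most two points, and any two points of the graph lie on a line. The remaining assertions now follow from Proposition \ref{prop-shape}.
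\end{proof}

To prove Theorem \ref{thm-1d} we nest the barriers of section \ref{sec-super}, adding nearby waves first.

\begin{proof}[Proof of Theorem \ref{thm-1d}]
Take $\la=\min_KH''$. Assume first that $\mu=\sum_ie^{a(q_i)c_i}\delta_{q_i}$ has finite support. Bisect $K$ repeatedly into disjoint halves. For each resulting interval $J$ which contains some $q_i$, set
\[
\underline a_J:=\inf_Ja,\qquad\overline a_J:=\sup_Ja,\qquad V_J:=V_{\mu|_J},
\]
and define two functions $v_J^\pm$ as follows. If $J$ contains a single $q_i$, let $v_J^\pm:=\ell_{q_i}+c_i=V_J$. Otherwise, let $J',J''$ be the halves of $J$ and put
\[
v_J^+:=S_{\underline a_J}(v_{J'}^+,v_{J''}^+),\qquad v_J^-:=S_{\overline a_J}(v_{J'}^-,v_{J''}^-),
\]
where a half which contains no $q_i$ is omitted. By Lemma \ref{lem-super} and induction, $v_J^+$ is a supersolution, $v_J^-$ is a subsolution, and both have slopes in $J$.

We claim that $v_J^-\le V_J\le v_J^+$. It suffices to treat the inductive step in which both halves are present. The numbers $d':=V_J-V_{J'}$ and $d'':=V_J-V_{J''}$ are nonnegative. Splitting the integral \eqref{eq-V} for $\mu|_J$ over $J'$ and $J''$ gives
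\[
e^{-\overline a_Jd'}+e^{-\overline a_Jd''}\le1\le e^{-\underline a_Jd'}+e^{-\underline a_Jd''}.
\]
This says that $S_{\overline a_J}(V_{J'},V_{J''})\le V_J\le S_{\underline a_J}(V_{J'},V_{J''})$, and the claim follows.

By \eqref{eq-S}, passing from the halves of $J$ to $J$ increases the supremum of $v^+-v^-$ by at most
\[
\big(1/\underline a_J-1/\overline a_J\big)\log2\le|J|\operatorname{Lip}_K(1/a)\log2 .
\]
Summing over the generations, we obtain $v_K^+-v_K^-\le C_0$.

By \eqref{eq-S} we also have $w_c^-\le v_K^-\le v_K^+\le w_c^+$. Lemma \ref{lem-trap} gives an entire solution between $v_K^-$ and $v_K^+$, and by Proposition \ref{prop-wc} it is $w_c$. Therefore
\begin{equation}\label{eq-fin}
|w_c-V_\mu|\le C_0\qquad\text{on }\R^2 .
\end{equation}

Now let $w\in\cE_K$. By Theorem \ref{thm-main}, $w$ is a limit of multi-wave solutions which vanish at the origin. Let $\mu_j$ be the corresponding measures in \eqref{eq-fin}. Since $|V_{\mu_j}(0,0)|\le C_0$, their masses are bounded above and away from zero. A subsequence converges weakly to some $\mu\ne0$. Then $V_{\mu_j}\to V_\mu$ pointwise, and $|w-V_\mu|\le C_0$.

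Conversely, given $\mu$, approximate it weakly by finitely supported measures. The solutions in \eqref{eq-fin} are then bounded at the origin. A subsequence of them converges to an entire solution within $C_0$ of $V_\mu$.
\end{proof}

\end{document}
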